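\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\AZ}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Stop}{\mathrm{Stop}}
\newcommand{\Good}{\mathrm{Good}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Odd kernels of minimal smoothness]{Uniform rectifiability, odd kernels of minimal smoothness, and convexity}
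\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an odd $n$-dimensional Calder\'on-Zygmund kernel with one derivative defines an $L^2$ bounded operator on every uniformly rectifiable set. Previous results required two derivatives. The Lipschitz condition cannot be replaced by any weaker modulus of continuity, in any dimension or codimension. For $n=1$ we characterize the continuous homogeneous odd kernels which are bounded on all uniformly rectifiable sets. In the plane, they are those whose restriction to the circle has a derivative in $L^2$. The positive results extend to non-doubling measures.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the smoothness that an odd kernel must have for the associated singular integral to be bounded in $L^2$ on rectifiable sets.

Let $0<n<d$ be integers. A Radon measure $\mu$ on $\R^d$ has \emph{growth of degree $n$} if $\mu(B(x,r))\le C_0r^n$ for all $x$ and $r$. It is \emph{AD regular} if also $\mu(B(x,r))\ge C_0^{-1}r^n$ for $x\in\supp\mu$ and $r\le\diam(\supp\mu)$. An AD regular measure is \emph{uniformly rectifiable} if its support has big pieces of Lipschitz images of $\R^n$, in the sense of David and Semmes \cite{DS}.

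We call $K$ a \emph{standard kernel of exponent} $\gamma\in(0,1]$ if
\begin{equation}\label{std}
|K(x)|\le \frac C{|x|^n},\qquad |K(x)-K(x')|\le C\,\frac{|x-x'|^\gamma}{|x|^{n+\gamma}}\quad\text{for }|x-x'|\le\frac{|x|}2 .
\end{equation}
For $\gamma=1$ the second condition says that $K$ is locally Lipschitz and $|\nabla K(x)|\lesssim|x|^{-n-1}$. We put
$$T_{\ve,R}\mu(x)=\int_{\ve<|x-y|\le R}K(x-y)\,d\mu(y),\qquad T_*\mu=\sup_{0<\ve<R<\infty}|T_{\ve,R}\mu|,$$
and $T_\ve=T_{\ve,\infty}$. The limit of $T_{\ve,R}\mu$ as $\ve\to0$, $R\to\infty$ is denoted by $\pv T\mu$. We say that $T_\mu$ is bounded in $L^2(\mu)$ if the operators $f\mapsto T_\ve(f\mu)$ are bounded there uniformly in $\ve$. Boundedness on a Lipschitz graph $\Gamma$ refers to $\mu=\HH^n_{|\Gamma}$, and our graphs may be rotated.

For odd $\mathcal C^\infty$ kernels, boundedness on uniformly rectifiable sets goes back to Coifman, McIntosh and Meyer \cite{CMM}, Coifman, David and Meyer \cite{CDM}, and David (see \cite{Da2}). Tolsa \cite{To2} lowered the assumption to
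\begin{equation}\label{c2}
|\nabla^jK(x)|\lesssim|x|^{-n-j},\qquad j=0,1,2,
\end{equation}
by means of his coefficients $\alpha$. To recall them, let $\dist_B(\mu,\nu)$ be the supremum of $|\int f\,d(\mu-\nu)|$ over the $1$-Lipschitz functions supported in the ball $B$, and set
$$\alpha(x,r)=\frac1{r^{n+1}}\inf_{c\ge0,\,L}\dist_{B(x,r)}(\mu,c\HH^n_{|L}),\qquad
\AZ(\mu)=\int\!\!\int_0^\infty\alpha(x,r)^2\,\frac{dr}r\,d\mu(x),$$
where $L$ ranges over the $n$-planes. The quantity $\AZ(\mu)$ is the continuous form of the dyadic sum $\sum_Q\alpha(Q)^2\mu(Q)$ of \cite{To2}.

Condition \eqref{c2} is also the hypothesis in the later results of Girela-Sarri\'on \cite{Gi} and of D\k{a}browski and Tolsa \cite{DT} for non-doubling measures. As far as we know, it has not been weakened. Our first result is that the main theorem of \cite{To2} holds with no second derivative.

\begin{theorem}\label{t1}
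Let $\mu$ be AD regular and let $K$ be an odd standard kernel of exponent $1$. Then
$$\|T_*\mu\|_{L^2(\mu)}^2\lesssim\AZ(\mu)+\mu(\R^d).$$
If $\AZ(\mu)<\infty$, then $\pv T\mu$ exists $\mu$-a.e.\ and $\|\pv T\mu\|_{L^2(\mu)}^2\lesssim\AZ(\mu)$. If $\mu$ is uniformly rectifiable, then $T_\mu$ is bounded in $L^2(\mu)$.
\end{theorem}

No weaker modulus of continuity is enough. In particular, the theorem is false for every exponent $\gamma<1$. Below, $\Omega$ always denotes a continuous odd function on $\R^d\setminus\{0\}$ which is homogeneous of degree $0$.

\begin{theorem}\label{t2}
Let $0<n<d$ and $\eta>0$. Let $\omega$ be concave and increasing on $[0,\infty)$, with $\omega(0)=0$ and $\omega(t)/t\to\infty$ as $t\to0$. Then there is an $\Omega$ with $|\Omega(u)-\Omega(v)|\le\omega(|u-v|)$ on $S^{d-1}$ such that the operator with kernel $\Omega(x)/|x|^n$ is unbounded on some $n$-dimensional Lipschitz graph of slope at most $\eta$.
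\end{theorem}

One may still ask exactly which kernels are bounded. For homogeneous kernels and $n=1$ we have a complete answer. It involves the following condition: \emph{there is a norm $N$ on $\R^d$ such that}
\begin{equation}\label{N}
\min(|u|,|v|)\,|\Omega(u)-\Omega(v)|^2\le N(u)+N(v)-N(u+v)\qquad\text{for all }u,v\neq0 .
\end{equation}
If $\Omega$ is Lipschitz on the sphere, a multiple of the Euclidean norm will do.

\begin{theorem}\label{t3}
Let $K(x)=\Omega(x)/|x|^n$.
\begin{itemize}
\item[(a)] If \eqref{N} holds, then $T_\mu$ is bounded in $L^2(\mu)$ for every $n$-dimensional uniformly rectifiable measure $\mu$.
\item[(b)] If $n=1$ and, for some $\eta>0$, $T$ is bounded on each Lipschitz graph of slope at most $\eta$, then \eqref{N} holds.
\item[(c)] If $d=2$, then \eqref{N} holds if and only if $\Omega$ belongs to the Sobolev space $W^{1,2}(S^1)$.
\end{itemize}
\end{theorem}

For $n\ge2$ we do not have a characterization of individual kernels; see Remark \ref{rem}.

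Finally we remove the AD regularity. Put $\Theta(x,r)=\mu(B(x,r))/r^n$ and
$$\beta(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\frac{\dist(y,L)^2}{r^2}\,d\mu(y),\qquad
\BB(\mu)=\int\!\!\int_0^\infty\beta(x,r)^2\,\Theta(x,r)\,\frac{dr}r\,d\mu(x).$$

\begin{theorem}\label{t4}
Let $K$ be an odd standard kernel of exponent $1$, or let $K(x)=\Omega(x)/|x|^n$ with $\Omega$ satisfying \eqref{N}. Let $\mu$ have growth of degree $n$. If $\mu$ has compact support, then
\begin{equation}\label{e4}
\|T_*\mu\|_{L^2(\mu)}^2\lesssim\BB(\mu)+\mu(\R^d).
\end{equation}
For arbitrary support, $T_\mu$ is bounded in $L^2(\mu)$ provided that
\begin{equation}\label{carl}
\int_B\int_0^{r(B)}\beta(x,r)^2\,\Theta(x,r)\,\frac{dr}r\,d\mu(x)\le C\mu(B)\qquad\text{for every ball }B.
\end{equation}
\end{theorem}

Under \eqref{c2} this is the result of \cite{Gi}, which builds on \cite{To1} and \cite{AT}. For $d=n+1$ and $\mu$ without atoms, it is proved in \cite[Theorem 1.2]{DT} that the $L^2(\mu)$ boundedness of the Riesz transform implies the growth condition and \eqref{carl}. Hence it implies the boundedness of all the operators in Theorem \ref{t4}. In particular, in the plane, \emph{$\Omega(x)/|x|$ is bounded in $L^2(\mu)$ for every atomless $\mu$ for which the Cauchy transform is bounded if and only if $\Omega\in W^{1,2}(S^1)$.}

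Theorem \ref{t1} is proved in Sections \ref{s3} and \ref{s4}. We keep from \cite{To2} the decomposition of $T$ into dyadic pieces, the comparison with flat measures, and the use of an intermediate scale to obtain quasiorthogonality. The second derivative is avoided in Lemma \ref{high}. There we cut the rough part of the kernel into small bumps, and show that the integral of each bump is almost invariant under tangential translations.

Theorems \ref{t2} and \ref{t3} are proved in Sections \ref{s5} and \ref{s6}. The upper bound combines Jensen's inequality with Plancherel's theorem; the use of the latter to check the $T(1)$ condition is in the spirit of Melnikov and Verdera \cite{MV}. The lower bound is a Bellman function argument. Its iteration of piecewise affine graphs is related to David's lower bound for the Cauchy integral \cite{Da1} and to the constructions of Murai \cite{Mu}. Section \ref{s7} contains the proof of Theorem \ref{t4}.

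\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on fixed parameters such as $n$, $d$, $C_0$ and the constants of the kernel. We set $E=\supp\mu$. We fix a radial $\mathcal C^\infty$ function $\psi$ with $\chi_{B(0,1/2)}\le\psi\le\chi_{B(0,1)}$, and put $r_j=2^{-j}$ and $\psi_j(x)=\psi(x/r_j)$. The orthogonal projection onto $V$ is $\pi_V$.

On a Lipschitz graph we use the coordinates of the base plane and Lebesgue measure. Truncating in these coordinates changes $T_\ve$ by an operator dominated by the Hardy-Littlewood maximal operator.

We will use three known results.

\smallskip
(i) \emph{The $T(1)$ theorem} (\cite{DJ}, \cite{NTV}, \cite[Chapter 9]{To3}). Let $\mu$ have growth of degree $n$, let $T$ have an antisymmetric standard kernel $k(x,y)$, and let $\lambda\geq1$. If $\int_Q|T_\ve(\chi_Q\mu)|^2d\mu\lesssim\mu(\lambda Q)$ for all cubes $Q$ and all $\ve>0$, then $T_\mu$ is bounded in $L^2(\mu)$, with a bound depending only on the constants involved.

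\smallskip
(ii) \emph{Big pieces.} Call an odd standard kernel \emph{good} if $T$ is bounded on every Lipschitz graph, with a bound depending only on the slope. If $K$ is good and $\mu$ is uniformly rectifiable, then $f\mapsto T_*(f\mu)$ is bounded in $L^p(\mu)$ for $1<p<\infty$, with a bound depending only on $K$, $p$ and the constants of $\mu$. This is David's good $\lambda$ theorem (\cite[Part III]{Da2}; see \cite[Theorem 2.22]{To3} for general standard kernels). It is applied twice, since uniformly rectifiable sets have big pieces of sets with big pieces of Lipschitz graphs \cite{AS}.

\smallskip
(iii) \emph{The coefficients $\alpha$ on graphs} \cite[Theorem 1.1]{To2}. If $\mu$ has bounded density with respect to $\HH^n$ on a Lipschitz graph, then $\int_B\int_0^{r(B)}\alpha(x,r)^2\frac{dr}r\,d\mu\lesssim r(B)^n$ for every ball $B$. The constant depends only on the slope, the bound for the density and the dimensions.

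\section{Approximation by flat measures through a point}\label{s3}

In this section and the next, $\mu$ is AD regular and all indices satisfy $r_j\le4\diam E$. Norms are those of $L^2(\mu)$, and $\MM$ is the centered maximal operator of $\mu$.

Let $\FF$ be the family of measures $\sigma=c\HH^n_{|V}$, where $V$ is an $n$-dimensional linear subspace and $C_1^{-1}\le c\le C_1$. Here $C_1=C_1(n,d,C_0)$ is large. Let $\sigma^x$ be the translate of $\sigma$ by $x$. For $x\in E$ and $j\le m$ set
$$a_j(x)=r_j^{-n-1}\min_{\sigma\in\FF}\dist_{B(x,20r_j)}(\mu,\sigma^x),\qquad b_{j,m}=\sum_{i=j}^ma_i .$$
These functions are continuous, and $a_j\lesssim1$. We denote a minimizer by $\sigma_{x,j}$ and its subspace by $V_{x,j}$. The next two lemmas are variants of Lemmas 5.2 and 3.4 of \cite{To2}.

\begin{lemma}\label{pointed}
$\sum_j\|a_j\|^2\lesssim\AZ(\mu)$.
\end{lemma}

\begin{proof}
Put $\alpha_j(x)=\alpha(x,40r_j)$, so that $\sum_j\|\alpha_j\|^2\lesssim\AZ(\mu)$. Fix $x\in E$. Let $c_j\HH^n_{|L_j}$ be a minimizer for $\alpha_j(x)$, let $x_j$ be the projection of $x$ onto $L_j$, and let $z_j$ be the barycenter of the measure $\psi_j(\cdot-x)\mu$.

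Suppose that $\alpha_j(x)\le\ve_0$, with $\ve_0$ small. Testing with $\psi_j(\cdot-x)$ shows that $L_j$ meets $B(x,r_j)$ and that $c_j\gtrsim1$. Testing with $\psi_{j-2}(\cdot-x)$ then gives $c_j\lesssim1$. This fixes $C_1$. For $i=j,j+1$, the function $y\mapsto\psi_i(y-x)(y-x_j)$ has Lipschitz constant $\lesssim1$, and by symmetry its integral over $L_j$ vanishes. Thus
$$|z_j-x_j|+|z_{j+1}-x_j|\lesssim\alpha_j(x)r_j .$$
In particular $|z_j-z_{j+1}|\lesssim\alpha_j(x)r_j$, and this last bound is trivial if $\alpha_j(x)>\ve_0$.

Since $z_i\to x$, we get $|x-x_j|\lesssim\sum_{i\ge j}\alpha_i(x)r_i$ whenever $\alpha_j(x)\le\ve_0$. Translating $L_j$ by $x-x_j$, we obtain
$$a_j(x)\lesssim\sum_{i\ge j}2^{j-i}\alpha_i(x).$$
Again this is trivial if $\alpha_j(x)>\ve_0$. Young's inequality concludes the proof.
\end{proof}

For $\sigma=c\HH^n_{|V}$ and $\sigma'=c'\HH^n_{|V'}$ in $\FF$, set $\rho(\sigma,\sigma')=|c-c'|+\|\pi_V-\pi_{V'}\|$. For every $r>0$ we have
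\begin{equation}\label{rho}
\rho(\sigma,\sigma')\approx r^{-n-1}\dist_{B(0,r)}(\sigma,\sigma').
\end{equation}
Indeed, take $r=1$. The integrals $\int\psi(y)y_iy_k\,d\sigma$ are a fixed multiple of the entries of $c\pi_V$, and the trace of this matrix is $cn$. This gives $\lesssim$. For the converse, use an orthogonal map $O$ with $OV=V'$ and $\|O-\mathrm{Id}\|\lesssim\|\pi_V-\pi_{V'}\|$.

\begin{lemma}\label{compare}
Let $x,y\in E$.
\begin{itemize}
\item[(a)] If $j\le m$, then $\rho(\sigma_{x,j},\sigma_{x,m})\lesssim b_{j,m}(x)$.
\item[(b)] If $|x-y|\le15r_j$, then
$r_j^{-1}\dist(y-x,V_{x,j})+\rho(\sigma_{x,j},\sigma_{y,j})\lesssim a_j(x)+a_j(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{rho} to consecutive scales. For (b), note that
$$\dist_{B(y,r_j)}(\sigma_{x,j}^x,\sigma_{y,j}^y)\lesssim r_j^{n+1}(a_j(x)+a_j(y)).$$
Let $\pi$ be the projection onto $V_{x,j}^\perp$. The function $w\mapsto\psi_j(w-y)\pi(w-x)$ vanishes on the support of the first measure. Its integral against the second is $c\,r_j^n\pi(y-x)$, with $c\approx1$. This bounds $|\pi(y-x)|$. Since $\sigma_{x,j}^y$ is the translate of $\sigma_{x,j}^x$ by $\pi(y-x)$, the bound for $\rho$ follows from \eqref{rho}.
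\end{proof}

\section{Quasiorthogonality for kernels with one derivative}\label{s4}

\subsection{Decomposition of $T\mu$}
Let $K$ be as in Theorem \ref{t1}. The kernel $K_j=(\psi_j-\psi_{j+1})K$ is odd and supported in $\{r_j/4\le|x|\le r_j\}$, and $\Lip K_j\lesssim r_j^{-n-1}$. Put $f_j=K_j*\mu$. This function would vanish on $E$ for the excluded indices $j$. Since $\int K_j\,d\sigma=0$ for $\sigma\in\FF$,
\begin{equation}\label{size}
|f_j|\lesssim a_j\qquad\text{on }E.
\end{equation}

Let $Z_m$ be a maximal $r_m$-separated subset of $E$. Take smooth functions $\vphi_z\ge0$, $z\in Z_m$, supported in $B(z,3r_m)$, such that $\sum_z\vphi_z=1$ on $E$, $\int\vphi_z\,d\mu\approx r_m^n$, and $|\nabla^i\vphi_z|\lesssim r_m^{-i}$ for $i\le2$. Define
$$P_mf=\sum_{z\in Z_m}\frac{\int f\vphi_z\,d\mu}{\int\vphi_z\,d\mu}\,\vphi_z .$$
The operator $P_m$ is self-adjoint, $P_m1=1$, and its kernel is $\lesssim r_m^{-n}\chi_{\{|x-y|\le6r_m\}}$. So $|P_mf|\lesssim\MM f$. For $f\in L^2(\mu)$ we have $P_mf\to f$ a.e.\ as $m\to\infty$. If $E$ is unbounded, also $P_mf\to0$ as $m\to-\infty$.

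\subsection{Estimates at large scales}

\begin{lemma}\label{low}
If $m\le j$, then $|P_mf_j|\lesssim2^{m-j}\MM b_{m,j}$ on $E$.
\end{lemma}

\begin{proof}
Fix $z\in Z_m$, and put $\vphi=\vphi_z$ and $B=B(z,4r_m)$. It is enough to show that
\begin{equation}\label{low1}
\Bigl|\int\vphi f_j\,d\mu\Bigr|\lesssim\frac{r_j}{r_m}\int_Bb_{m,j}\,d\mu .
\end{equation}
Let $H_x(u)=K_j(u)(\vphi(x+u)-\vphi(x))$. This function is supported in $B(0,r_j)$, it has Lipschitz constant $\lesssim r_j^{-n}r_m^{-1}$, and it vanishes identically unless $x\in B$. By the oddness of $K_j$,
$$2\int\vphi f_j\,d\mu=\int G\,d\mu,\qquad\text{where}\quad G(x)=\int H_x(y-x)\,d\mu(y).$$
Choose $w\in E\cap B$ such that $a_m(w)$ does not exceed the $\mu$-mean of $a_m$ on $B$. Put $\sigma=\sigma_{w,m}$ and $\widetilde G(x)=\int H_x\,d\sigma$ for $x\in\R^d$. For $x\in E\cap B$, \eqref{rho} and Lemma \ref{compare} give
$$|G(x)-\widetilde G(x)|\lesssim\frac{r_j}{r_m}\bigl(a_j(x)+\rho(\sigma_{x,j},\sigma)\bigr)\lesssim\frac{r_j}{r_m}\bigl(b_{m,j}(x)+a_m(w)\bigr).$$
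The function $\widetilde G$ is supported in $B$, and $\Lip\widetilde G\lesssim r_j/r_m^2$ by the bound on $\nabla^2\vphi$. Also $\int\widetilde G\,d\sigma^w=0$, by Fubini's theorem and the invariance of $\sigma^w$ under translations by $u\in V_{w,m}$. Hence $|\int\widetilde G\,d\mu|\lesssim(r_j/r_m)\,r_m^na_m(w)$, and \eqref{low1} follows.
\end{proof}

\subsection{Estimates at small scales}

\begin{lemma}\label{high}
If $m\ge j$, then $|f_j-P_mf_j|\lesssim2^{(j-m)/2}\MM b_{j,m}$ on $E$.
\end{lemma}

\begin{proof}
By scaling we may take $j=0$. Write $b=b_{0,m}$; by continuity, $b\le\MM b$. It suffices to prove that, for $x,x'\in E$ with $|x-x'|\le6r_m$,
\begin{equation}\label{high1}
|f_0(x')-f_0(x)|\lesssim2^{-m/2}\bigl(\MM b(x)+b(x')\bigr),
\end{equation}
since we can then average in $x'$.

Let $v$ be the projection of $x'-x$ onto $V_{x,0}$. By Lemma \ref{compare}, $|x'-x-v|\lesssim r_m(b(x)+b(x'))$. As $\Lip f_0\lesssim1$ on $\R^d$, we may replace $f_0(x')$ by $f_0(x+v)$ in \eqref{high1}.

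Put $l=[m/2]$ and $s=r_l$, so that $|v|\le6s$. Let $K^\flat$ be the convolution of $K_0$ with a smooth approximate identity supported in $B(0,s)$, and let $K^\sharp=K_0-K^\flat$. Both kernels are supported in $B(0,2)$, and
$$|\nabla^2K^\flat|\lesssim s^{-1},\qquad|K^\sharp|\lesssim s,\qquad\Lip K^\sharp\lesssim1 .$$

\emph{The smooth part.} The function $g(y)=K^\flat(x+v-y)-K^\flat(x-y)$ is supported in $B(x,8)$, and $\Lip g\lesssim r_m/s$. Its integral against $\sigma_{x,0}^x$ vanishes because $v\in V_{x,0}$. So $|\int g\,d\mu|\lesssim2^{-m/2}a_0(x)$.

\emph{The rough part.} Use a smooth partition of unity of $\R^d$ at scale $s$ to write $K^\sharp(x-y)=\sum_ik_i(y)$. Here $k_i$ is supported in $B(y_i,s)$, with $y_i\in B(x,3)$, and the balls $B_i=B(y_i,8s)$ have bounded overlap. Since $|K^\sharp|\lesssim s$, we still have $\Lip k_i\lesssim1$. We must estimate the sum of the integrals
$$I_i=\int\bigl(k_i(y-v)-k_i(y)\bigr)\,d\mu(y).$$
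If $I_i\neq0$, then $B(y_i,7s)$ meets $E$, and so $\mu(B_i)\approx s^n$. Choose $w\in E\cap B_i$ such that $b(w)$ does not exceed the $\mu$-mean of $b$ on $B_i$. Let $\nu=\sigma_{w,l}^w$, and let $v'$ be the projection of $v$ onto $V_{w,l}$. Since $|w-x|\le11$, Lemma \ref{compare} gives
$$|v-v'|\lesssim s\,\rho(\sigma_{x,0},\sigma_{w,l})\lesssim s\,(a_0(x)+b(w)).$$
The integrand of $I_i$ is supported in $B(w,15s)$, so replacing $\mu$ by $\nu$ produces an error $\lesssim s^{n+1}a_l(w)$. The measure $\nu$ is invariant under translation by $v'$, and thus
$$\Bigl|\int\bigl(k_i(y-v)-k_i(y)\bigr)d\nu\Bigr|=\Bigl|\int\bigl(k_i(y-v)-k_i(y-v')\bigr)d\nu\Bigr|\lesssim s^n|v-v'| .$$
Therefore $|I_i|\lesssim s\int_{B_i}(a_0(x)+b)\,d\mu$. Summing over $i$ we get $\sum_i|I_i|\lesssim s\,\MM b(x)$, which proves \eqref{high1}.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
We may assume that $\AZ(\mu)<\infty$. Put $\lambda_j=\sum_i2^{-|i-j|/4}\|a_i\|$, so that $\sum_j\lambda_j^2\lesssim\AZ(\mu)$ by Lemma \ref{pointed}. By \eqref{size} and the last two lemmas, $\|f_j\|\lesssim\lambda_j$ and
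\begin{equation}\label{both}
\|P_mf_j\|\lesssim2^{-|j-m|/4}\lambda_j\quad(m\le j),\qquad\|f_j-P_mf_j\|\lesssim2^{-|j-m|/4}\lambda_j\quad(m\ge j).
\end{equation}
For $j\le k$ and $m=[(j+k)/2]$ we deduce that
$$|\langle f_j,f_k\rangle|\le|\langle f_j-P_mf_j,f_k\rangle|+|\langle f_j,P_mf_k\rangle|\lesssim2^{-|j-k|/8}\lambda_j\lambda_k .$$
Hence $f=\sum_jf_j$ converges unconditionally in $L^2(\mu)$, and $\|f\|^2\lesssim\AZ(\mu)$.

Let $g_m=\sum_{j\le m}f_j$. Then
$$g_m-P_mf=\sum_{j\le m}(f_j-P_mf_j)-\sum_{j>m}P_mf_j,$$
and \eqref{both} gives $\sum_m\|g_m-P_mf\|^2\lesssim\AZ(\mu)$. It follows that $\|\sup_m|g_m|\|^2\lesssim\AZ(\mu)$. It also follows that, a.e., $g_m\to f$ as $m\to\infty$ and $g_m\to0$ as $m\to-\infty$. (If $E$ is bounded, we put $g_m=0$ for the excluded indices.)

Next we pass to sharp truncations. For $x\in E$,
\begin{equation}\label{sharp}
\Bigl|\int_{\ve<|x-y|\le R}K_j(x-y)\,d\mu(y)\Bigr|\lesssim a_j(x)^{1/2}.
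\end{equation}
To see this, let $0<\delta\le1$, and replace the characteristic function of the annulus by a radial cutoff with transition shells of width $\delta r_j$. By oddness, the new integral is $\lesssim a_j(x)/\delta$. Testing with radial bumps shows that the parts of the shells in $B(x,r_j)$ have measure $\lesssim(\delta+a_j(x)/\delta)r_j^n$. Optimizing in $\delta$ gives \eqref{sharp}.

Now $T_{\ve,R}\mu$ is the sum of a difference $g_m-g_{m'}$, with $r_m\approx\ve$ and $r_{m'}\approx R$, and of a bounded number of integrals as in \eqref{sharp}, with $r_j\approx\ve$ or $r_j\approx R$. Thus $T_*\mu\lesssim\sup_m|g_m|+1$, which gives the first assertion. Since $\sum_ja_j(x)^2<\infty$ a.e., we also get $\pv T\mu=f$ a.e., which gives the second.

Finally, consider the graph of a Lipschitz map $A:\R^n\to\R^{d-n}$ and a cube $I\subset\R^n$. Let $\mu_I$ be the image of Lebesgue measure on $I$ under $x\mapsto(x,A(x))$. This measure is AD regular. By (iii) and the trivial bound $\alpha(x,r)\lesssim|I|/r^n$, we have $\AZ(\mu_I)\lesssim|I|$. So $\|T_*\mu_I\|^2_{L^2(\mu_I)}\lesssim|I|$. By the $T(1)$ theorem in $\R^n$ the kernel $K$ is good, and (ii) gives the last assertion. \qed

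\section{Homogeneous kernels and convex functions}\label{s5}

\subsection{Preliminary lemmas}
Let $B\subset\R^k$ be an open ball, or $\R^k$ itself, and let $\Phi$ be convex on $B$. We say that $\Phi$ \emph{controls} a function $F$ on $B$ if, for $b,c\in B$ and $0<\theta<1$,
\begin{equation}\label{C1}
\theta(1-\theta)|F(b)-F(c)|^2\le\Delta_\theta\Phi(b,c):=\theta\Phi(b)+(1-\theta)\Phi(c)-\Phi(\theta b+(1-\theta)c).
\end{equation}
Let $\Phi'(c;\cdot)$ denote the one-sided directional derivative, which is sublinear. Dividing by $\theta$ and letting $\theta\to0$, we get
\begin{equation}\label{C2}
|F(b)-F(c)|^2\le\Phi(b)-\Phi(c)-\Phi'(c;b-c)\qquad\text{for }b,c\in B.
\end{equation}
Apply \eqref{C2} to the pairs $(b,a)$ and $(c,a)$, where $a=\theta b+(1-\theta)c$. By sublinearity,
\begin{equation}\label{C3}
\theta|F(b)-F(a)|^2+(1-\theta)|F(c)-F(a)|^2\le\Delta_\theta\Phi(b,c).
\end{equation}
This in turn implies \eqref{C1}, so the three conditions are equivalent.

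The function $|p|^2$ controls every $1$-Lipschitz function. Hence, if $F$ is bounded and controlled by $\Phi$, and $h$ is bounded and Lipschitz, then $hF$ is controlled by $C\Phi+C|p|^2$.

\begin{lemma}\label{norm}
For an orthogonal map $O$ of $\R^d$, put $G_O(p)=\Omega(O(1,p))$, $p\in\R^{d-1}$. If \eqref{N} holds, then $G_O$ is controlled on $\R^{d-1}$ by $N(O(1,p))$. Conversely, if each $G_O$ is controlled by a convex function on some ball centered at $0$, then \eqref{N} holds.
\end{lemma}

\begin{proof}
For the first statement take $u=\theta\,O(1,b)$ and $v=(1-\theta)\,O(1,c)$ in \eqref{N}.

Conversely, let $\Phi$ control $G_O$ on a ball $B$. After shrinking $B$, we may assume that $\Phi$ is Lipschitz. Define $N_O(O(t,y))=\sup(\xi t+\zeta\cdot y)$, where the supremum is over the affine functions $\xi+\zeta\cdot p$ supporting $\Phi$ at some point of $B$. Then $N_O$ is finite and sublinear on $\R^d$. It equals $t\,\Phi(p)$ at the points $O(t,tp)$, $t>0$, $p\in B$, which form an open cone. For $u=O(t,tb)$ and $v=O(t',t'c)$ in this cone, \eqref{C1} with $\theta=t/(t+t')$ gives
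$$N_O(u)+N_O(v)-N_O(u+v)\ge\frac{tt'}{t+t'}\,|\Omega(u)-\Omega(v)|^2\gtrsim\min(|u|,|v|)\,|\Omega(u)-\Omega(v)|^2 .$$
Choose finitely many of these cones covering the sphere. There is $\delta>0$ such that any two vectors making an angle less than $\delta$ lie in a common one. If the angle is at least $\delta$, then $|u|+|v|-|u+v|\gtrsim_\delta\min(|u|,|v|)$. As $\Omega$ is bounded, a large multiple of the norm $|u|+\sum_O(N_O(u)+N_O(-u))$ satisfies \eqref{N}.
\end{proof}

\begin{lemma}\label{sob}
Let $B\subset\R$ be a bounded interval. If $F$ is controlled on $B$ by a convex function, then $F\in W^{1,2}_{loc}(B)$. If $F\in W^{1,2}(B)$, then $F$ is controlled by a convex $\Phi$ with $0\le\Phi\lesssim|B|\int_B|F'|^2$.
\end{lemma}

\begin{proof}
For $c<b$, \eqref{C2} gives $|F(b)-F(c)|^2/(b-c)\le\Phi_+'(b)-\Phi_+'(c)$. Summing over a partition of a compact subinterval, we obtain F.~Riesz's criterion for $W^{1,2}$.

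Conversely, let $w$ be the non-centered maximal function of $F'\chi_B$, so that $\|w\|_2\lesssim\|F'\|_2$. Define $\Phi$ by $\Phi''=2w^2$, with $\Phi=\Phi'=0$ at the center of $B$. The right side of \eqref{C2} is the integral of $2|b-s|w(s)^2$ over the interval between $b$ and $c$. On that interval $w\ge|F(b)-F(c)|/|b-c|$, so \eqref{C2} holds.
\end{proof}

These two lemmas prove part (c) of Theorem \ref{t3}.

\subsection{The estimate on curves}
For a Lipschitz map $A:\R\to\R^k$, put
$$m_t(x)=\frac{A(x+t)-A(x)}t,\qquad
T_\ve^{F,A}f(x)=\int_{|x-y|>\ve}F\Bigl(\frac{A(x)-A(y)}{x-y}\Bigr)\frac{f(y)}{x-y}\,dy .$$

\begin{lemma}\label{curve}
Suppose that $\Phi$ controls $F$ on $B(0,2M)\subset\R^k$, and that $|F|\le\Lambda$ and $|\Phi|\le\Lambda^2$ there. If $\|A'\|_\infty\le M$, then $\|T_\ve^{F,A}\|_{L^2\to L^2}\le C\Lambda$, with $C$ independent of $M$ and $\ve$.
\end{lemma}

\begin{proof}
On the closed ball of radius $M$ we have $\Lip\Phi\lesssim\Lambda^2/M$. Subtracting an affine function, we may assume that $\Phi(0)=0$ and $0\le\Phi\lesssim\Lambda^2$ there. By \eqref{C2}, $|F(b)-F(c)|^2\lesssim\Lambda^2|b-c|/M$. So the kernel is antisymmetric and standard, with exponent $1/2$ and constant $C\Lambda$. By the $T(1)$ theorem, it suffices to show that $\int_I|T_\ve^{F,A}\chi_I|^2\lesssim\Lambda^2|I|$ for every interval $I$ and every $\ve<|I|$.

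We may suppose that $A'=0$ outside $I$. Put $u_t=F(m_t)-F(0)\in L^2(\R)$ and
$$S(x)=\int_\ve^{|I|}\bigl(u_t(x-t)-u_t(x)\bigr)\frac{dt}t .$$
For $x\in I$ we have $|T_\ve^{F,A}\chi_I(x)-S(x)|\lesssim\Lambda\log(|I|/\dist(x,\partial I))$. So it is enough to prove that
\begin{equation}\label{Sbound}
\|S\|_2^2\lesssim h_0:=\int\Phi(A')\,dx\lesssim\Lambda^2|I| .
\end{equation}

Let $h(t)=\int\Phi(m_t)\,dx$. By Jensen's inequality, $0\le h(t)\le h_0$. Fix $s>0$, and put $\theta=1/(1+s)$ and $\tau=t/\theta$. Splitting the interval $[x,x+\tau]$ in two ways, we get
$$m_\tau(x)=\theta m_t(x)+(1-\theta)m_{st}(x+t)=\theta m_t(x+st)+(1-\theta)m_{st}(x).$$
Apply \eqref{C3} to each of these identities and integrate in $x$. Both $\theta\|u_t-u_\tau\|_2^2$ and $\theta\|u_t(\cdot+st)-u_\tau\|_2^2$ are then at most
$$\theta h(\theta\tau)+(1-\theta)h((1-\theta)\tau)-h(\tau).$$
For $0<\kappa<1$ and $0<\delta<L$,
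$$\int_\delta^L\bigl(h(\kappa\tau)-h(\tau)\bigr)\frac{d\tau}\tau=\int_{\kappa\delta}^\delta h\,\frac{d\tau}\tau-\int_{\kappa L}^Lh\,\frac{d\tau}\tau\le h_0\log\frac1\kappa .$$
Using this with $\kappa=\theta$ and $\kappa=1-\theta$, we obtain
\begin{equation}\label{entropy}
\int_0^\infty\|u_t(\cdot+st)-u_t\|_2^2\,\frac{dt}t\le4h_0\Bigl(\log(1+s)+s\log\Bigl(1+\frac1s\Bigr)\Bigr).
\end{equation}

Let $c_0=\int_0^\infty|e^{is}-1|^2s^{-3/2}\,ds$. By the Cauchy-Schwarz inequality,
$$|\widehat S(\xi)|^2=\Bigl|\int_\ve^{|I|}(e^{-it\xi}-1)\,\widehat{u_t}(\xi)\,\frac{dt}t\Bigr|^2\le c_0\int_0^\infty|t\xi|^{1/2}|\widehat{u_t}(\xi)|^2\,\frac{dt}t .$$
Since $c_0|t\xi|^{1/2}=\int_0^\infty|e^{ist\xi}-1|^2s^{-3/2}ds$, Plancherel's theorem gives
$$\|S\|_2^2\le\int_0^\infty\!\!\int_0^\infty\|u_t(\cdot+st)-u_t\|_2^2\,\frac{dt}t\,\frac{ds}{s^{3/2}} .$$
The right side of \eqref{entropy} is integrable against $s^{-3/2}ds$, and \eqref{Sbound} follows.
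\end{proof}

\subsection{Proof of Theorem \ref{t3}(a)}
For unit vectors $u,v$, \eqref{N} and the triangle inequality give $|\Omega(u)-\Omega(v)|^2\le N(u-v)$. So $K$ is standard of exponent $1/2$.

Consider the graph of $A:\R^n\to\R^{d-n}$, with slope at most $M$. For $e\in S^{n-1}$ put
$$F_e(p)=K(e,p)=\Omega(e,p)(1+|p|^2)^{-n/2},\qquad p\in\R^{d-n}.$$
By Lemma \ref{norm}, $F_e$ is controlled by $CN(e,p)+C|p|^2$. So Lemma \ref{curve} applies to $F_e$, uniformly in $e$ and in the choice of orthogonal coordinates. In polar coordinates, the truncated operator on the graph is
\begin{equation}\label{rot}
\frac12\int_{S^{n-1}}\int_{|t|>\ve}F_e\Bigl(\frac{A(x)-A(x-te)}t\Bigr)f(x-te)\,\frac{dt}t\,de .
\end{equation}
By Lemma \ref{curve} on the lines parallel to $e$, and Minkowski's inequality, $K$ is good. Now apply (ii). \qed

\begin{remark}\label{rem}
For $k=1$, Lemmas \ref{sob} and \ref{curve} give
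$$\|T_\ve^{F,A}\|\lesssim\|F\|_\infty+\|A'\|_\infty^{1/2}\|F'\|_2 .$$
With $F(p)=(1+ip)^{-1}$ this is Murai's bound $C(1+\|A'\|_\infty)^{1/2}$ for the Cauchy integral \cite{Mu}, which is sharp by \cite{Da1}. It does not contain the uniform bound for $F(p)=p^j$, $\|A'\|_\infty\le1$, recently obtained in \cite{HMP}.

If $d=n+1$, then $\int_{S^{n-1}}\|F_e\|^2_{W^{1,2}(-2M,2M)}\,de\lesssim_M\|\Omega\|^2_{W^{1,2}(S^n)}$. By \eqref{rot}, every H\"older continuous $\Omega\in W^{1,2}(S^n)$ therefore gives a good kernel. For $n\ge2$ such a function need not be H\"older of exponent $1/2$, so in this case \eqref{N} is not necessary.
\end{remark}

\section{Necessary conditions}\label{s6}

\begin{lemma}\label{bell}
Let $F$ be continuous on the closed ball of radius $\eta$ centered at $0$ in $\R^k$. Suppose that $\sup_\ve\|T_\ve^{F,A}\|<\infty$ for each $A$ with $\|A'\|_\infty\le\eta$. Then $F$ is controlled by a convex function on the open ball $B=B(0,\eta/2)$.
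\end{lemma}

\begin{proof}
\emph{Reductions.} The norms are bounded by a constant $\Lambda$ independent of $A$. Otherwise there would be maps $A_i$, numbers $\ve_i$ and bounded intervals $I_i$ such that $T_{\ve_i}^{F,A_i}$ has norm at least $i$ on $L^2(I_i)$. After translations the intervals are disjoint. A map $A$ with $A'=A_i'$ on $I_i$, and $A'=0$ elsewhere, then contradicts the hypothesis. We may also assume that $|F|\le\Lambda$.

Let $F_\delta$ be a mollification of $F$ at scale $\delta<\eta/2$. If $A'$ takes values in $B$, then $T_\ve^{F_\delta,A}$ is an average of the operators associated with $F$ and the maps $A(x)-qx$, $|q|\le\delta$. So its norm is at most $\Lambda$. We will show that $F_\delta$ is controlled on $B$ by a convex function bounded by $9\Lambda^2$. A subsequence of these convex functions converges pointwise as $\delta\to0$, and \eqref{C1} passes to the limit. Thus we may assume that $F$ is Lipschitz on $B$.

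\emph{The Bellman function.} For $p\in B$, let $\mathcal P(p)$ be the set of maps $A$ whose derivative is a $1$-periodic step function with values in $B$ and mean $p$. For such $A$ put
$$S_A(x)=\int_0^\infty\bigl(F(m_t(x-t))-F(m_t(x))\bigr)\frac{dt}t .$$
The difference in parentheses vanishes when $t$ is less than the distance from $x$ to the jumps of $A'$. It is $O(1/t)$ for large $t$, because $m_t=p+O(1/t)$. Hence $S_A$ is $1$-periodic and belongs to $L^2(0,1)$. By Fubini's theorem, $\int_0^1S_A=0$.

For an integer $L$ and a.e.\ $x\in[-L,L]$,
$$|S_A(x)|\le\lim_{\ve\to0}\bigl|T_\ve^{F,A}\chi_{[-2L,2L]}(x)\bigr|+\Lambda\log3+O(1/L).$$
Take the $L^2$ mean over $[-L,L]$, use Fatou's lemma, and let $L\to\infty$. We get $\|S_A\|_{L^2(0,1)}\le3\Lambda$. Define
$$\Phi(p)=-\sup_{A\in\mathcal P(p)}\int_0^1|S_A|^2\ \in[-9\Lambda^2,0].$$

\emph{Convexity.} Fix $b,c\in B$ and $0<\theta<1$. Let $A_\theta'$ be $1$-periodic, equal to $b$ on $(0,\theta)$ and to $c$ on $(\theta,1)$. We claim that
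\begin{equation}\label{gap}
\Delta_\theta\Phi(b,c)\ge\int_0^1|S_{A_\theta}|^2 .
\end{equation}
Take $X\in\mathcal P(b)$ and $Y\in\mathcal P(c)$. For a positive integer $q$, define $Z_q\in\mathcal P(\theta b+(1-\theta)c)$ by $Z_q(0)=A_\theta(0)$ and
$$Z_q'(x)=X'\Bigl(\frac{qx}\theta\Bigr)\ \text{ on }(0,\theta),\qquad Z_q'(x)=Y'\Bigl(\frac{q(x-\theta)}{1-\theta}\Bigr)\ \text{ on }(\theta,1).$$
Then $Z_q-A_\theta=O(1/q)$ uniformly. For small $\delta>0$ and a.e.\ $x\in(\delta,\theta-\delta)$ we have
$$S_{Z_q}(x)=S_X(qx/\theta)+S_{A_\theta}(x)+O\bigl(1/(q\delta)\bigr).$$
Indeed, for $t<\delta$ the integrand for $Z_q$ is the one for the rescaled map $X$, and the one for $A_\theta$ vanishes. For $t>\delta$, the integrands for $Z_q$ and $A_\theta$ differ by $O(1/(qt^2))$, and the one for the rescaled $X$ is $O(1/(qt^2))$. An analogous formula, with $Y$, holds on $(\theta+\delta,1-\delta)$.

Since $S_X$ and $S_Y$ have mean zero, their rescalings tend to $0$ weakly in $L^2$. Letting $q\to\infty$ and then $\delta\to0$, we obtain
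$$\liminf_{q\to\infty}\int_0^1|S_{Z_q}|^2\ge\theta\int_0^1|S_X|^2+(1-\theta)\int_0^1|S_Y|^2+\int_0^1|S_{A_\theta}|^2 .$$
Taking suprema over $X$ and $Y$ proves \eqref{gap}. In particular $\Phi$ is convex.

\emph{The limit $\theta\to0$.} Let $0<x<1$, and put $g(t)=F\bigl(c+\min(1,1/t)(b-c)\bigr)$. In the integral defining $S_{A_\theta}(\theta x)$, replace $t$ by $\theta t$. For $t\le\theta^{-1}-1$ the difference in parentheses becomes $g(t/x)-g(t/(1-x))$. For larger $t$ it is $O(1/t)$, uniformly in $\theta$. So, by Frullani's formula,
$$\lim_{\theta\to0}S_{A_\theta}(\theta x)=\int_0^\infty\Bigl(g\Bigl(\frac tx\Bigr)-g\Bigl(\frac t{1-x}\Bigr)\Bigr)\frac{dt}t=(F(b)-F(c))\log\frac x{1-x}.$$
Divide \eqref{gap} by $\theta$, keep only the integral over $(0,\theta)$, and use Fatou's lemma:
$$\Phi(b)-\Phi(c)-\Phi'(c;b-c)\ge|F(b)-F(c)|^2\int_0^1\log^2\frac x{1-x}\,dx=\frac{\pi^2}3\,|F(b)-F(c)|^2 .$$
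This gives \eqref{C2}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t3}(b)]
Let $O$ be orthogonal and put $F(p)=K(O(1,p))$. As $K$ is odd and homogeneous of degree $-1$, the operator on the graph $\{O(x,A(x))\}$ is $T^{F,A}$. By Lemma \ref{bell}, $F$ is controlled near $0$ by a convex function. Hence so is $G_O(p)=(1+|p|^2)^{1/2}F(p)$, and Lemma \ref{norm} gives \eqref{N}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
Choose increasing odd integers $q_i$ with $q_i\,\omega(1/q_i)\ge2^i$, and define
$$\Omega_0(e^{i\vartheta})=\sum_{j\ge1}q_j^{-1}\cos(q_j\vartheta).$$
By concavity and monotonicity, $\min(t,1/q_j)\le2^{-j}\omega(t)$ for all $t>0$. So $\Omega_0$ is odd and has modulus of continuity $\lesssim\omega$. Its derivative is not in $L^2$, since its Fourier coefficients do not tend to $0$. By parts (b) and (c) of Theorem \ref{t3}, the kernel $K_0(z)=\Omega_0(z/|z|)/|z|$ is unbounded on some Lipschitz graph $\Gamma_0\subset\R^2$ of slope at most $\eta$.

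Put $G(z)=|z|\,\Omega_0(z/|z|)$. Since $\lambda\,\omega(t/\lambda)\le\omega(t)$ for $\lambda\le1$, and $t\lesssim\omega(t)$ for $t\le2$, the function $G$ has modulus of continuity $\lesssim\omega$ on the unit disc. For $(z,w)\in\R^2\times\R^{d-2}$ define
$$K(z,w)=\frac{G(z)}{|(z,w)|^{n+1}},\qquad\Gamma=\Gamma_0\times\R^{n-1}\times\{0\}.$$
A small multiple of $K$ has the form required in the theorem. For $n=1$ we are done. For $n\ge2$, let
$$k_\ve(z)=\int_{\R^{n-1}}K(z,w)\,\chi_{\{|(z,w)|>\ve\}}\,dw .$$
Then $k_\ve(z)=c_nK_0(z)$ for $|z|>\ve$, with $c_n>0$, and $|k_\ve(z)|\lesssim1/\ve$ for $|z|\le\ve$.

Suppose that $T$ is bounded on $\Gamma$. Test $T_\ve$ against $f(z)\chi_{\{|w|<L\}}$ and $g(z)\chi_{\{|w|<L\}}$, with $f,g$ bounded and compactly supported. Divide by the volume of $\{|w|<L\}$ and let $L\to\infty$. We find that the kernels $k_\ve$ define uniformly bounded operators on $\Gamma_0$. Their parts in $\{|z|\le\ve\}$ are dominated by the maximal operator. So $K_0$ is bounded on $\Gamma_0$, a contradiction.
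\end{proof}

\section{Measures with polynomial growth}\label{s7}

The kernels in Theorem \ref{t4} have been shown to be good, and we will prove the theorem for every good kernel $K$. The strategy of approximating $\mu$ on each tree of a corona decomposition is that of \cite{To1} and \cite{Gi}. We give the argument in full, since those papers assume more smoothness. The trees will be summed by means of martingale differences, which are used in a similar way in \cite{DT}.

Put $K^\delta=(1-\psi(\cdot/\delta))K$. These kernels are good, uniformly in $\delta$.

\subsection{Measures close to a uniformly rectifiable set}

\begin{lemma}\label{approx}
Let $\Gamma$ be a bilipschitz image of $\R^n$, let $\nu$ be a finite measure, and let $t\ge0$ be a Borel function. Suppose that, for $\nu$-a.e.\ $x$, $\dist(x,\Gamma)\le t(x)$ and $\nu(B(x,r))\le r^n$ for all $r>t(x)$. Then
$$\int\sup_{\delta>t(x)}|T_\delta\nu(x)|^2\,d\nu(x)\lesssim\nu(\R^d).$$
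\end{lemma}

\begin{proof}
Let $D(x)=\inf_y(t(y)+|x-y|)$, the infimum being over the points $y$ where the hypotheses hold. Then $D$ is $1$-Lipschitz, $D\le t$ a.e., $\dist(x,\Gamma)\le D(x)$, and $\nu(B(x,r))\lesssim r^n$ for $r>D(x)$. Put $\sigma=\HH^n_{|\Gamma}$ and
$$\MM_\lambda g(x)=\sup_{r>D(x)}\frac1{r^n}\int_{B(x,r)}|g|\,d\lambda,\qquad\NN\lambda(x)=\sup_{\delta>D(x)}|K^\delta*\lambda(x)| .$$
The supremum in the statement is $\lesssim\NN\nu+1$, so it suffices to estimate $\NN\nu$.

For $\lambda=\sigma$ or $\lambda=\nu$, the operator $\MM_\lambda$ maps $L^p(\lambda)$ to $L^p(\nu)$ for $p>1$, by the $5r$-covering theorem and interpolation. If $\delta>D(x)$ and $x'\in\Gamma\cap B(x,2\delta)$, then \eqref{std} gives $|K^\delta*(h\sigma)(x)|\lesssim T_*(h\sigma)(x')+\MM_\sigma h(x)$. Averaging in $x'$ and using (ii), we get
\begin{equation}\label{Np}
\|\NN(h\sigma)\|_{L^p(\nu)}\lesssim\|h\|_{L^p(\sigma)},\qquad1<p<\infty .
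\end{equation}

Let $\sigma_y$ be the normalized restriction of $\sigma$ to $B(y,2D(y))$, or the Dirac mass $\delta_y$ if $D(y)=0$. Let $\widetilde\nu=\int\sigma_y\,d\nu(y)$. For continuous compactly supported $g$,
$$\int|g|\,d\widetilde\nu\lesssim\int\MM_\sigma g\,d\nu\lesssim\|g\|_{L^2(\sigma)}\,\nu(\R^d)^{1/2}.$$
So $\widetilde\nu=h\sigma$ with $\|h\|^2_{L^2(\sigma)}\lesssim\nu(\R^d)$, and \eqref{Np} gives the desired bound for $\NN\widetilde\nu$.

It remains to estimate $\int\NN(\delta_y-\sigma_y)\,d\nu(y)$. Let $D(y)>0$. If $|x-y|>4D(y)$, then $\NN(\delta_y-\sigma_y)(x)\lesssim D(y)^\gamma|x-y|^{-n-\gamma}$. For every $x$ we have $\NN\delta_y(x)\lesssim(D(x)+|x-y|)^{-n}\le D(y)^{-n}$. Also $\|\NN\sigma_y\|_{L^3(\nu)}\lesssim D(y)^{-2n/3}$, by \eqref{Np}. So, for $g\ge0$, H\"older's inequality on $B(y,4D(y))$ and a sum over the outer annuli give
$$\int g\,\NN(\delta_y-\sigma_y)\,d\nu\lesssim\bigl(\MM_\nu(g^{3/2})(y)\bigr)^{2/3}.$$
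The integral of the right side against $\nu$ is $\lesssim\|g\|_{L^2(\nu)}\,\nu(\R^d)^{1/2}$. The lemma follows by duality.
\end{proof}

\subsection{The corona decomposition}
Let $\mu$ have compact support and growth of degree $n$. We use the lattice of David and Mattila \cite{DM} and the corona decomposition of Azzam and Tolsa \cite{AT}, in the form stated in \cite[Sections 3 and 4]{Gi}. No kernel is involved in these results.

After a dilation, there are nested Borel partitions $\mathcal D_k$, $k\ge0$, of $E$, with $\mathcal D_0=\{E\}$. For $Q\in\mathcal D_k$ we put $\ell(Q)=A_0^{-k}$, where $A_0$ is a large constant. The cell $Q$ is contained in a ball $B_Q$ centered at a point $z_Q\in Q$, with $28\,\ell(Q)\le r(B_Q)\lesssim\ell(Q)$.

There is also a family $\Top$ of cells, with $E\in\Top$. For $R\in\Top$, let $\Stop(R)$ consist of the maximal cells of $\Top$ which are proper descendants of $R$. Let $\Good(R)$ be the part of $R$ that they do not cover, and put $\Theta_R=\mu(B_R)/r(B_R)^n$. Each $R\in\Top$ comes with a bilipschitz image $\Gamma_R$ of $\R^n$, with uniform constants, and the following hold.
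\begin{itemize}
\item[(1)] $\mu(\{x\in R:\dist(x,E\setminus R)\le\lambda\ell(R)\})\lesssim\lambda^{1/2}\mu(R)$ for $0<\lambda\le1$.
\item[(2)] $\mu(1.1B_Q)\lesssim\Theta_R\,\ell(Q)^n$ for every cell $Q\subset R$ not contained in a cell of $\Stop(R)$.
\item[(3)] $\mu(\Good(R)\setminus\Gamma_R)=0$. For each $Q\in\Stop(R)$ there is a cell $\widetilde Q$ with $Q\subset\widetilde Q\subset R$, $B_{\widetilde Q}\cap\Gamma_R\neq\varnothing$ and $\int_{2B_{\widetilde Q}\setminus Q}|y-z_Q|^{-n}\,d\mu(y)\lesssim\Theta_R$.
\item[(4)] $\Sigma:=\sum_{R\in\Top}\Theta_R^2\,\mu(R)\lesssim\BB(\mu)+\mu(\R^d)$.
\end{itemize}

\subsection{Proof of Theorem \ref{t4}}
We will show that $\|T_*\mu\|^2_{L^2(\mu)}\lesssim\Sigma$. Replacing $K$ by $K^\ve$ and letting $\ve\to0$ at the end, we may assume that $K$ is bounded. Put $f=K*\mu$, and let $\langle f\rangle_R$ be its $\mu$-mean on $R$.

\emph{Estimates inside a tree.} Let $R\in\Top$. On $Q\in\Stop(R)$ put $s_R=\ell(Q)$ and $t_R=\ell(\widetilde Q)$. On $\Good(R)$ put $s_R=t_R=0$. By (2), for $x\in R$,
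\begin{equation}\label{dens}
\Theta(x,r)\lesssim\Theta_R\qquad\text{if }s_R(x)\le r\le\ell(R).
\end{equation}
For the measure $\mu_{|R}$ the same bound holds for all $r\ge s_R(x)$. By (2) and (3), for a.e.\ $x\in R$,
$$\dist(x,\Gamma_R)\lesssim t_R(x),\qquad\int_{s_R(x)<|x-y|\le t_R(x)}\frac{d\mu(y)}{|x-y|^n}\lesssim\Theta_R .$$
Let $W_R(x)$ be the supremum of $|T_{\delta,\ell(R)}\mu(x)|$ over $\delta>0$ with $s_R(x)\le\delta\le\ell(R)$. We claim that
\begin{equation}\label{W}
\int_RW_R^2\,d\mu\lesssim\Theta_R^2\,\mu(R).
\end{equation}
By \eqref{dens}, the contribution of $\mu_{|E\setminus R}$ to $W_R(x)$ is $\lesssim\Theta_R\bigl(1+\log^+(\ell(R)/\dist(x,E\setminus R))\bigr)$, which is acceptable by (1). The contribution of $\mu_{|R}$ is $\lesssim\Theta_R+\sup_{\delta>Ct_R(x)}|T_\delta(\mu_{|R})(x)|$. This is acceptable by Lemma \ref{approx}, applied to $\nu=(C\Theta_R)^{-1}\mu_{|R}$ and $t=Ct_R$.

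\emph{Estimates for the means.} Put $e_R=\sup_{x\in R}|\langle f\rangle_R-T_{\ell(R)}\mu(x)|$. We claim that
\begin{equation}\label{eR}
\sum_{R\in\Top}e_R^2\,\mu(R)\lesssim\Sigma .
\end{equation}
By antisymmetry, $\langle f\rangle_R$ is the mean on $R$ of $K*\mu_{|E\setminus R}$. For $x,x'\in R$, \eqref{std} gives
\begin{align*}
|K*\mu_{|E\setminus R}(x')-T_{\ell(R)}\mu(x)|&\lesssim\sum_{k\le0}\Theta(x',A_0^k\ell(R))\,\chi_{\{\dist(x',E\setminus R)\le A_0^k\ell(R)\}}\\
&\quad+\sum_{k\ge0}A_0^{-k\gamma}\,\Theta(x',A_0^k\ell(R)).
\end{align*}
Average in $x'$, and use the Cauchy-Schwarz inequality and (1). With $\kappa=\min(\gamma,1/4)$ we get
$$e_R^2\,\mu(R)\lesssim\sum_{k\in\mathbb Z}A_0^{-\kappa|k|}\int_R\Theta(x,A_0^k\ell(R))^2\,d\mu(x).$$
For $x\in E$, let $E=R_0\supset R_1\supset\dots$ be the finite or infinite chain of cells of $\Top$ containing $x$. Their side lengths decrease by a factor at least $A_0$ at each step. So \eqref{dens} gives $\Theta(x,A_0^k\ell(R_i))\lesssim\Theta_{R_{i'}}$ for some $i'$ with $|i'-i|\le|k|$; if the radius exceeds $\ell(E)$, take $i'=0$. Hence
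$$\sum_i\Theta(x,A_0^k\ell(R_i))^2\lesssim(1+|k|)\sum_i\Theta_{R_i}^2 .$$
Integrating in $x$ and summing in $k$ proves \eqref{eR}.

\emph{Summation over the trees.} Put $g_i(x)=\langle f\rangle_{R_i}$ if the cell $R_i$ of the chain of $x$ exists, and $g_i(x)=f(x)$ otherwise. This is a martingale, and $g_0=0$ by antisymmetry. If $R_i=R$, then
$$|g_{i+1}-g_i|\le W_R+e_R+e_Q\ \text{ on }Q\in\Stop(R),\qquad|g_{i+1}-g_i|\le W_R+e_R\ \text{ on }\Good(R).$$
By orthogonality, Doob's inequality, \eqref{W} and \eqref{eR}, we get $\|\sup_i|g_i|\|^2_{L^2(\mu)}\lesssim\Sigma$.

Given $x\in E$ and $0<\delta\le\ell(E)$, choose $i$ with $s_{R_i}(x)\le\delta\le\ell(R_i)$. Then
$$|T_\delta\mu(x)|\le|g_i(x)|+e_{R_i}+W_{R_i}(x).$$
For $\delta>\ell(E)$ we have $|T_\delta\mu(x)|\lesssim\Theta_E$. Using \eqref{W} and \eqref{eR} once more, we obtain $\|T_*\mu\|_{L^2(\mu)}^2\lesssim\Sigma$. By (4), this proves \eqref{e4}.

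Finally, assume \eqref{carl}, and let $Q$ be a cube in $\R^d$. Then $\BB(\mu_{|Q})\lesssim\mu(2\sqrt d\,Q)$: use \eqref{carl} for $r\lesssim\diam Q$, and the bound $(\mu(Q)/r^n)^2$ for the integrand when $r$ is larger. Applying \eqref{e4} to $\mu_{|Q}$, we get the hypothesis of the $T(1)$ theorem. So $T_\mu$ is bounded in $L^2(\mu)$. \qed

\end{document}
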